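\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pv}{\operatorname{pv}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Finite-Time Self-Contact in the Peskin Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Peskin problem describes a closed Hookean string carried by the two-dimensional Stokes flow that its own tension generates. We prove that a smooth embedded string can touch itself in finite time, with no external force and with the same viscosity on both sides. Two distinct material points collide, and the enclosed fluid pinches off into two drops. In particular, smooth solutions need not be global. The collapse is asymptotically self-similar with a large exponent. Its profile is built from two explicit limit problems by a fixed point argument in the complex domain.
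\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

An elastic string immersed in a viscous fluid loses energy and encloses a constant area, and its only equilibria are circles. It is natural to ask whether every smooth string relaxes to a circle. One possible obstruction is self-contact. For two parts of the string to meet, the fluid between them must be expelled in finite time, which no Lipschitz flow can do. We show that the string can generate such a flow by itself, in the simplest version of Peskin's immersed boundary model \cite{Pe}.

\subsection{Formulation}
Let $X(\theta,t)\in\R^2$ be the position of the material point $\theta\in\Sb=\R/2\pi\mathbb Z$. The Peskin problem is
\[
-\Delta u+\nabla p=\int_\Sb\p_\theta^2X\,\delta(\cdot-X)\,d\theta,\qquad \nabla\cdot u=0,\qquad \p_tX=u(X,t),
\]
with $u\to0$ at infinity. This is the case $A_\mu=0$ of the system in \cite{GMS}, with the physical constants removed by rescaling time. Inserting the Stokeslet and integrating by parts gives
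\begin{equation}\label{peskin}
\p_tX(\theta)=\pv\int_\Sb K\big(X(\theta')-X(\theta),\p_\theta X(\theta')\big)\,d\theta',
\end{equation}
where, with $d^\pm=d_1\pm id_2$,
\begin{equation}\label{kernel}
K(d,v)=\frac1{4\pi}\,\frac{2(d\cdot v)^2-|d|^2|v|^2}{|d|^4}\,d
=\frac1{8\pi}\Big[\Big(\frac{v^+}{d^+}\Big)^2+\Big(\frac{v^-}{d^-}\Big)^2\Big]d .
\end{equation}
The second form, essentially that of \cite{TW}, defines $K$ for complex vectors. A configuration is admissible when
\[
|X|_*=\inf_{\theta\ne\theta'}\frac{|X(\theta)-X(\theta')|}{|\theta-\theta'|}>0 .
\]

\subsection{Singularities and Related Results}
Local well-posedness and the stability of circles are due to Lin and Tong \cite{LT} and to Mori, Rodenberg and Spirn \cite{MRS}. We use the following facts from \cite{MRS}. Solutions of \eqref{peskin} in $C([0,T];C^{1,\alpha})\cap C^1([0,T];C^{\alpha})$ with $|X|_*>0$ and smooth data are unique, and solutions in this class with little H\"older data are $C^\infty$ in $\theta$ for $t>0$. It is also shown there that $\|\p_\theta X\|_{C^\alpha}/|X|_*$ must diverge at a finite maximal time.

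Garc\'ia-Ju\'arez, Mori and Strain \cite{GMS} proved global existence for medium size data in a critical Wiener space, allowing a viscosity contrast, and drew attention to the large data dynamics. The critical theory was developed further in \cite{CN,CS,GH,CHN}; see \cite{GHKMZ} for three dimensions and for a recent survey. Tong \cite{To} constructed global solutions for a straight string. Tong and Wei \cite{TW} proved global regularity for arbitrary stretching when
\[
\Big|\arg\frac{\p_\theta X^+(\theta)\,\p_\theta X^+(\theta')}{(X^+(\theta)-X^+(\theta'))^2}\Big|<\frac\pi4
\quad\text{for all }\theta\neq\theta'.
\]
None of these works decides whether a smooth string can touch itself.

Self-contact is known for a viscous fluid with a free surface \cite{CCFGG,CoS1}, where the gap is empty. When a fluid fills the gap, contact of a locally smooth interface has been excluded in several models \cite{FIL,GS,CoS2}. Accordingly, our string forms corners at the moment of contact.

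Three ideas below are borrowed. The strain near the singular point is dominated by a sum over many scales, as in Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{El}. We pass from a profile to a finite energy solution by finite codimension stability, as in \cite{CRS,EP}. The smoothing estimate in Lemma \ref{lemF} is that of \cite{MRS}.

\subsection{Notation and Functional Spaces}
For $P=(x,y)$ we write $P^\dagger=(-x,y)$. This is both the mirror image of $P$ and the value at $P$ of the basic strain field. For a curve $X:\R\to\R^2$ avoiding the origin, set
\begin{equation}\label{uX}
u_X(P)=\sum_{\tilde X\in\{X,X^\dagger\}}\int_\R\big[K(\tilde X-P,\tilde X')-K(\tilde X,\tilde X')\big]\,ds .
\end{equation}
This is the velocity produced by $X$ and its mirror image, minus its value at the origin. It is divergence free and $u_X(P^\dagger)=u_X(P)^\dagger$.

We use Miranda's theorem \cite{Mi}, \cite[Theorem 4.17]{DLM} in the following form. The potential of a $C^{1/2}$ density on a $C^{1,1/2}$ curve, with a smooth odd kernel homogeneous of degree $-1$, is $C^{1/2}$ up to the curve from each side. The bound depends only on these norms and on the arc-chord constant. For the potentials in \eqref{uX}, both one-sided limits equal the principal value, because $\pv\int_\R K(tv+n,v)\,dt=0$ for $n\perp v$.

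For $\tau>0$ let $\varrho=\varrho_\tau(\theta)=(\tau^2+\theta^2)^{1/2}$, and define
\[
\|f\|_{r,p}=\sup_\theta\ \varrho(\theta)^{-p}\,\big\|f(\theta+\varrho(\theta)\,\cdot)\big\|_{C^r([-1/2,1/2])}.
\]
Here $C^{5/4}=C^{1,1/4}$, and so on. The unit disc is $\D$. A function on a symmetric subset of $\mathbb C$ is called \emph{symmetric} if $f(\bar s)=\overline{f(s)}$.

\subsection{Main Results}

\begin{thm}[Main Result]\label{main}
There are $T>0$, $\beta>2$ and $X_0\in C^\infty(\Sb;\R^2)$ with $|X_0|_*>0$ such that the solution of \eqref{peskin} is smooth and embedded on $[0,T)$, and has the following properties.
\begin{enumerate}
\item $X(t)$ is bounded in $C^{1,1/4}(\Sb)$, and converges in $C^1$ to a curve $X_T$ as $t\to T$.
\item $|X(0,t)-X(\pi,t)|\approx(T-t)^\beta$. Thus $X_T(0)=X_T(\pi)$. This is the only self-intersection of $X_T$, and $X_T$ bounds two disjoint drops, each with a corner at the contact point.
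\item $X(\pi-\theta,t)=X(\theta,t)^\dagger$. With $\tau=T-t$ and $Y$ as in Theorem \ref{profile},
\[
X(\theta,t)=c(t)+\tau^\beta Y(\theta/\tau)+O\big((\tau+|\theta|)^{\beta+\gamma}\big),\qquad|\theta|\le\tfrac12,
\]
for some $\gamma>0$ and some Lipschitz vertical translation $c(t)$.
\end{enumerate}
\end{thm}

\begin{thm}[Profile]\label{profile}
There are arbitrarily large $\beta$ for which the equation
\begin{equation}\label{profeq}
sY'=\beta Y+u_Y(Y)
\end{equation}
has a solution that is an injective immersion $Y:\R\to\{x>0\}$, with $\|Y\|_{3/2,\beta}<\infty$ for $\tau=1$. As $s\to\pm\infty$ we have $|s|^{-\beta}Y\to A_\pm$ and $|s|^{-\beta}sY'\to\beta A_\pm$. The vectors $A_+$ and $A_-$ are linearly independent and lie in $\{x>0\}$.
\end{thm}

\begin{remark}
The quantity $\|\p_\theta X\|_{C^{1/4}}/|X|_*$ diverges through its denominator alone. The tension also vanishes at the contact point. We do not claim that the singularity is stable, and we do not treat unequal viscosities.
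\end{remark}

The following informal picture may help. The profile is a U with a flat \emph{floor} $[a,b]\times\{0\}$ and two tall \emph{walls}, and the second strand is its mirror image. A wall whose tension is proportional to height stretches the fluid along itself at all smaller scales. Summed over many scales, this gives a strain close to $\beta P^\dagger$, which contracts the two floors at the self-similar rate. What remains on the floors is a velocity $V$ of order one, proportional to a parameter $w$ measuring the tension of the walls.

The two floors can hold their places only if $w>1$. Walls that stayed vertical forever would give $w=1/2$. Ours turn horizontal at a very large distance. The horizontal parts produce the opposite strain, so the vertical parts must carry more tension, and $w$ rises to about $1.14$.

\subsection{Outline}
Section \ref{secLimit} solves the limit problems for the walls and for the floor. Section \ref{secApriori} contains the a priori estimates. Section \ref{secProfile} proves Theorem \ref{profile}, and Section \ref{secMain} proves Theorem \ref{main}.

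\section{The limit problems}\label{secLimit}

\subsection{The Walls}
Below, $\beta m(\eta)$ will be the strain at distance about $e^{\beta\eta}$ from the origin, and $e^\ell$ will be the label $|s|$ found there. Given a function $m$, let $\eta_f$ be the first positive zero of $\int_0^\eta m/(1+m)$, and put
\[
\sigma=\operatorname{sgn}(\eta_f-\eta),\qquad \ell(\eta)=\int_0^\eta\frac{d\eta'}{1+\sigma m},\qquad
\mathcal Z[m,w]=\sigma w(1+\sigma m)e^{-\ell}.
\]
Thus $\eta_f$ is the first positive solution of $\ell(\eta)=\eta$. It marks the place where the walls turn.

\begin{lemma}\label{lemWall}
For $1.1\le w\le1.15$, the solution of $m'=-\mathcal Z[m,w]$, $m(0)=1$, has $\eta_f<\infty$ and $-0.4<m(\eta_f)<0$. For $\eta\ge\eta_f$ it satisfies
\begin{equation}\label{defE}
(1-m)^{-1}+we^{-\ell}=1+\mathcal E(w).
\end{equation}
The function $\mathcal E$ has an isolated zero $w_*\in(1.1,1.15)$ at which it passes from negative to positive values.
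\end{lemma}

\begin{proof}
The quantity $(1+\sigma m)^{-1}+we^{-\ell}$ is constant on each side of $\eta_f$. Before $\eta_f$ it equals $q=w+\frac12$, and integrating $d\eta/d\ell=1+m$ gives $e^{q\eta}=1+2q(e^\ell-1)$. Hence $s_f=e^{\eta_f}$ is the unique root $s>1$ of $s^q=1+2q(s-1)$. This root is simple, so $m(\eta_f)<0$. With $v=q-w/s_f=(1+m(\eta_f))^{-1}<1.65$ we get $m(\eta_f)>-0.4$ and
\[
\mathcal E(w)=\frac v{2v-1}+\frac w{s_f}-1,
\]
which is real analytic in $w$. For $w=1.1$, the inequality $5.5^{1.6}<15.4$ gives $w/s_f<0.2$, so $\mathcal E<\frac{1.4}{1.8}-0.8<0$. For $w=1.15$, the inequality $5^{1.65}>14.2$ gives $w/s_f>0.23$, so $\mathcal E>\frac{1.42}{1.84}-0.77>0$.
\end{proof}

Let $m_*,\ell_*$ be the solution for $w=w_*$. After $\eta_f$ we have $m_*=-w_*e^{-\ell_*}/(1-w_*e^{-\ell_*})$, which tends to zero.

\subsection{The Floor}
For $0<a<1<b$ define the odd function
\[
V(x)=V_{a,b,w}(x)=cx+\frac w2\sum_{x_j\in\{\pm a,\pm b\}}(x-x_j)\log|x-x_j|,
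\]
with $c$ chosen so that $V(1)=0$. Put $I=\pv\int_a^bdx/V$. For nonreal $x$, we denote by $V(x)$ the analytic continuation from $(a,b)$.

\begin{lemma}\label{lemFloor}
Let $w=w_*$. Along the curve $V'(1)=1$, parametrized by $b$, the function $I$ has an isolated zero $(a_*,b_*)$ at which it passes from negative to positive values. For these parameters there is a symmetric holomorphic function $x_*$ on $\D$, of class $C^1$ and bi-Lipschitz on $\overline\D$, such that
\[
sx_*'=V(x_*),\qquad x_*(-1)=a_*,\quad x_*(0)=1,\quad x_*(1)=b_*,
\]
and $\Im x_*(s)>0$ whenever $s\in\overline\D$ and $\Im s>0$.
\end{lemma}

\begin{proof}
\emph{The sign of $V$.} Let
\[
\phi(t)=\sum_{n\ge1}\frac{t^{2n}}{n(2n-1)},\qquad \psi(t)=\sum_{n\ge1}\frac{t^{2n}}{n(2n+1)},
\]
so that $\psi\le\phi$ and $\psi(1)=2-2\log2$. Let $h(t)=2-\psi(t)$ for $t\le1$, and $h(t)=2\log t+\phi(1/t)$ for $t\ge1$. For $x>0$,
\begin{equation}\label{Vh}
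\frac{V(x)}{wx}=\frac12\big[h(x/a)+h(x/b)-h(1/a)-h(1/b)\big].
\end{equation}
The condition $V'(1)=1$ reads
\[
\sum_{n\ge1}\Big(\frac{a^{2n}}{2n-1}+\frac{b^{-2n}}{2n+1}\Big)=1-\frac1{w_*}\in(0.09,0.131).
\]
It defines $a$ as an increasing analytic function of $b$. We consider the part of this curve where $ab\ge1$. There $a^2<0.131$ and $\frac43a^2/(1-a^2)>0.09$. Hence $\alpha=\log(1/a)$ lies in $(1,1.4)$, and $\phi(a)<0.2$.

For $x=at$ with $0<t\le1$, formula \eqref{Vh} gives
\begin{equation}\label{Vgap}
-\frac{V(x)}{wx}=\alpha-1+\frac12\big[\psi(t)+\psi(x/b)+\phi(a)-\psi(1/b)\big]\in\Big[\frac{t^2}6,\,0.9\Big].
\end{equation}
For $x\ge b$ we use $h\ge1$ on $[1,\infty)$ to get $V/(wx)\ge\log x-0.6>0$. On $(a,b)$ the function $V'$ is concave and $V'(1)>0$. Therefore $V<0$ on $(0,1)$ and $V>0$ on $(1,\infty)$. By \eqref{Vh}, also $|V|\le wx|\log x|$ on $[a,b]$.

\emph{The zero of $I$.} When $ab=1$ and $0<l<\alpha$, the sum of the values of $V/(wx)$ at $x=e^{l}$ and $x=e^{-l}$ is
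\[
\frac12\sum_{n\ge1}\frac{a^{2n}}n\Big(\frac1{2n-1}-\frac1{2n+1}\Big)(e^{2nl}+e^{-2nl}-2)>0 .
\]
Hence $I<0$. As $b\to\infty$, the integral over $[a,2]$ converges to a finite limit, while $V\le wx\log x$ makes the rest diverge to $+\infty$. Moreover $I$ is analytic in $b$, as one sees by subtracting $1/(x\log x)$ and substituting $x=a^t$, $x=b^t$. This gives $(a_*,b_*)$. We drop the stars for the rest of the proof.

\emph{The function $x_*$.} Let $\tilde V$ be the continuation of $V$ to the closed upper half plane. On the real line $\Re\tilde V=V$ and
\[
\Im\tilde V=-\frac{\pi w}2\big[(x-b)_++(a-x)_++(-a-x)_++(-b-x)_+\big]\le0 .
\]
The only real zero of $\tilde V$ is $x=1$, and $\tilde V\sim2wx\log x$ at infinity. Its argument therefore has zero net change along $(-\infty,1)$ and along $(1,\infty)$. It changes by $-\pi$ over a small semicircle above $1$, and by $+\pi$ over a large one. Thus $\tilde V$ has no zeros in the upper half plane.

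Since $V'(1)=1$, the equation $S'/S=1/\tilde V$ has a holomorphic solution with a simple zero at $1$, real on $(a,b)$. Since $I=0$, we can normalize it by $S(b)=1$ and $S(a)=-1$. Clearly $|S|\to\infty$ at infinity.

We claim that $|S|>1$ on $\R\setminus[a,b]$. There $(\log|S|)'=V/|\tilde V|^2$, so by the sign of $V$ it suffices to prove $|S(-1)|>1$. Write $V(at)=-wa\rho(t)$. Then
\[
\log|S(-a)|=\frac1w\int_0^1\Big(\frac\rho{\rho^2+\frac{\pi^2}4(1-t)^2}-\frac\rho{\rho^2+\frac{\pi^2}4(1+t)^2}\Big)dt .
\]
The integrand is positive. On $[0.8,1]$ we have $0.085\le\rho\le0.9$ by \eqref{Vgap}, so the integrand exceeds $0.79-0.12$. Hence $\log|S(-a)|>0.13/w$. On $(-1,-a)$ we have $|\Im\tilde V|=\pi w|x|$, so
\[
\log|S(-a)|-\log|S(-1)|\le\frac1{\pi^2w}\int_a^1\frac{|\log x|}x\,dx=\frac{\alpha^2}{2\pi^2w}<\frac{0.1}w .
\]
This proves the claim.

Extend $S$ by reflection across $(a,b)$. The component of $\{|S|<1\}$ containing $1$ is mapped properly onto $\D$, and $S'=S/V\neq0$. So $S$ has an inverse $x_*$ on $\D$, and $sx_*'=V(x_*)$. The equation extends $x_*$ to a $C^1$ function on $\overline\D$. By the claim, its boundary values are nonreal except at $\pm1$. It is injective and $x_*'\neq0$, so it is bi-Lipschitz.
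\end{proof}

\subsection{Linearization on the Floor}
Let $\mathcal A$ be the set of symmetric holomorphic functions on $\D$ with $x(0)=1$ and $x'$ bounded, with distance $\|x'-\tilde x'\|_\infty$. For $x$ near $x_*$ put
\[
\mathcal V(x,w)(s)=V_{x(-1),x(1),w}(x(s)).
\]
The logarithms are defined by writing $x(\pm1)-x(s)$ as $\pm1-s$ times a difference quotient, which is uniformly close to that of $x_*$. The $s$-derivative of $\mathcal V$ has only logarithmic singularities, at $\pm1$. Hence $\mathcal V$ is an analytic map with values in $C^{1/2}(\overline\D)$. Note that $\mathcal V(x,w)(0)=0$.

\begin{lemma}\label{lemLS}
Let $(a,b,w)$ be near $(a_*,b_*,w_*)$, and let $e\in H^\infty(\D)$ be small and symmetric, with $e(0)=0$. There is a unique $(x^\sharp,c_1,c_2)\in\mathcal A\times\R^2$ near $(x_*,0,0)$, depending smoothly on these data, such that
\[
s(x^\sharp)'=\mathcal V(x^\sharp,w)+e+(c_1s+c_2s^2)x_*',\qquad x^\sharp(-1)=a,\quad x^\sharp(1)=b .
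\]
If $e=0$, then $c_1$ has the sign of $1-V'(1)$. If in addition $V'(1)=1$, then $c_2$ has the sign of $I$.
\end{lemma}

\begin{proof}
Write the variation of $x^\sharp$ as $x_*'q$, with $q(0)=q(\pm1)=0$. Since $sx_*''+x_*'=V'(x_*)x_*'$, the linearized equation is
\[
sq'-q=f/x_*'+c_1s+c_2s^2,\qquad f\in H^\infty,\quad f(0)=0 .
\]
Its linear Taylor coefficient determines $c_1$. The conditions $q(\pm1)=0$ then determine $c_2$ and the homogeneous solution, a multiple of $s$. The derivative of $x_*'q$ is bounded, because $x_*''$ is only logarithmically singular at $\pm1$. The implicit function theorem applies.

For $e=0$, the linear Taylor coefficient gives $(x^\sharp)'(0)(1-V'(1))=c_1x_*'(0)$. If $c_1=0$, we divide the equation by $sV(x^\sharp)$ and integrate to get $I=c_2\int_{-1}^1sx_*'/V(x^\sharp)\,ds$. This integrand is positive.
\end{proof}

The height of the floor is governed by an operator on the unit circle. Let $\mathsf p\in L^2(\p\D)$ be the symmetric function with
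\[
\mathsf p(s)=V'(x_*(s))+\frac{i\pi w_*}{2s}\qquad\text{for }\Im s>0 .
\]
Let $\lambda_*\in\R$ be its mean, and $g_*(e^{i\vartheta})=\exp\big(i\int_0^\vartheta(\lambda_*-\mathsf p)\big)$. Then $g_*\in H^1(\p\D)$ is symmetric and nowhere zero, $g_*(1)=1$, and $sg_*'+\mathsf pg_*=\lambda_*g_*$. On symmetric functions,
\[
\mathcal L(h,\lambda)=sh'+(\mathsf p-\lambda_*)h-\lambda g_*
\]
is an isomorphism from $\{h\in H^1:h(1)=0\}\times\R$ onto $L^2$, as the substitution $h=g_*q$ shows. Let $\Pi_N$ be the projection on frequencies $|n|\le N$, and put
\[
\mathcal L_N(h,\lambda)=sh'-\lambda_*h+\Pi_N\big(\mathsf p\,\Pi_Nh-\lambda g_*\big).
\]
Multiplication by $\mathsf p$ is compact from $H^1$ to $L^2$. Hence $\mathcal L_N\to\mathcal L$ in norm, and $\mathcal L_N^{-1}$ is bounded uniformly for large $N$.

\section{A priori estimates}\label{secApriori}

Let $k$ be a large integer with $(-1)^{k+1}g_*(-1)>0$. We will solve
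\begin{equation}\label{eqk}
sX'=\beta X+\kappa u_X(X),\qquad \beta=\frac{k+1+\lambda}2,\quad\kappa=\frac{\pi w}\beta,
\end{equation}
with $(\lambda,w)$ near $(\lambda_*,w_*)$. Then $Y(s)=X(\kappa s)$ solves \eqref{profeq}.

\subsection{The Admissible Set}
By Lemma \ref{lemFloor} there is $c_0\in(0,\pi/2)$ such that, on the closed upper half disc,
\begin{equation}\label{angles}
\begin{gathered}
\arg(x_*-b_*)\in[c_0,\pi],\\
\arg(x_*-x_j)\in[0,\pi-c_0]\quad\text{for }x_j=a_*,-a_*,-b_* .
\end{gathered}
\end{equation}
Let $\varphi=(\pi-c_0)/2$. Fix $H$ large and then $\eps$ small. Near $s=\pm1$ define the reference height
\[
\zeta(s)=\eps\,g_*(\pm1)\,s^{k+1}/(k+1).
\]
The \emph{flap} $D_{\pm1}$ is the component containing $\pm1$ of the set where $|s|\ge1$ and $\zeta(s)$ lies in the convex hull of $0$, $H$, $\frac H2e^{i\varphi}$, $\frac H2e^{-i\varphi}$. It has diameter $O(k^{-1}\log k)$. Its \emph{tip} $s_{\pm1}$ is the point where $\zeta=H$. The set $D=\overline\D\cup D_1\cup D_{-1}$ is star-shaped about $0$. We extend $g_*$ to $D_{\pm1}$ by the constant $g_*(\pm1)$. Finally, put $\eta(P)=\frac2k\log(2|P|/H)$.

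The set $\mathcal K$ consists of the tuples $(X,m,u,b,\nu,w,\lambda)$ with the following properties.

\smallskip
\noindent(K1) $X=(x,y)$ is continuous and symmetric on $D$, and holomorphic in its interior. We have $x(0)=1$ and
\[
|x'-x_*'|\le\eps_2\ \text{ in }\D,\qquad |x'-x_*'(\pm1)|\le\eps_2(1+|\p_s\zeta|)\ \text{ in }D_{\pm1}.
\]
The function $g=y'/(\eps s^k)$ satisfies $g(1)=1$ and
\[
\|g-g_*\|_{H^1(\p\D)}\le C_2,\qquad |g-g_*|\le\eps_1\ \text{ on }\p\D\cup D_{1}\cup D_{-1}.
\]
The function $sX'-(0,ky)$ is bounded by $k^{1/2}$ on $D$. So is its $C^{1/2}$ norm as a function of real $\zeta\in[3H/4,H]$, in each flap.

\smallskip
\noindent(K2) $m(0)=1$ and $|m'|\le C_1e^{-0.9\eta}$. On $[0,\eta_1]$ we have $|m-m_*|\le\eps_3e^{L\eta}$. For $\eta\ge\eta_1$,
\[
\tfrac12e^{-1.1(\eta-\eta_1)}\le m(\eta)/m_*(\eta_1)\le2e^{-0.9(\eta-\eta_1)} .
\]

\noindent(K3) $u$ is a divergence free field on $\{|P|\ge H/2\}$ with $u(P^\dagger)=u(P)^\dagger$. The field $v=u-\frac k2m(\eta)P^\dagger$ satisfies $[v]\le k^{1/2}$, where
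\[
[v]=\sup_{r\ge H/2}e^{0.9\eta(r)}\,\big\|r^{-1}v(r\,\cdot)\big\|_{C^{1/2}(1\le|P|\le2)} .
\]

\noindent(K4) $|b-b_*|\le\eps_4$, $|\nu-1|\le\eps_5$, $|w-w_*|\le\eps_5$ and $|\lambda-\lambda_*|\le\eps_1$. The number $a$ is then defined by $V_{a,b,w}'(1)=\nu$.

\smallskip
The set $\mathcal K$ is convex, and compact for locally uniform convergence. It is nonempty for large $k$. To see this, approximate $x_*$ by a polynomial and $g_*$ by a trigonometric polynomial, take a smooth $m$ near $m_*$, and take $u=\frac k2\nabla^\perp(m(\eta)xy)$, where $\nabla^\perp=(-\p_y,\p_x)$.

The remaining constants are fixed in Proposition \ref{invariance}. In this section $\eta_1$ is large, and $\eps_1$, $\eps_2$, $\eps_3e^{L\eta_1}$ are small. The symbol $o(1)$ refers to $k\to\infty$ and is uniform on $\mathcal K$. For large $k$, the constants $C$ do not depend on $C_1$, $C_2$ or the $\eps_j$.

By (K1), in $\D$ we have $|y'|\le\eps\max|g|$ and $y=o(1)$. In the flaps, $x=x(\pm1)+o(1)$ and $y=\zeta+O(\eps_1|\zeta|)+o(1)$. By (K1) and Cauchy's estimates, $X$ is bounded in $C^{1,1/2}$ as a function of real $\zeta\in[H/16,H]$.

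\subsection{A Priori Estimates on the Walls}
Let $\tilde u$ be the convolution of $u$ with a radial mollifier of radius $\varsigma<1$. It is smooth and obeys (K3) on $\{|P|\ge3H/4\}$, up to a constant factor. We extend $X$ along the real axis beyond the tips by
\begin{equation}\label{wallODE}
sX'=\beta X+\tilde u(X)+\chi\big(k\log(s/s_{\pm1})\big)\,d_\pm .
\end{equation}
Here $\chi$ is a smooth cutoff with $\chi(0)=1$, vanishing on $[1,\infty)$, and $d_\pm$ is chosen to make $X'$ continuous at the tip. By (K1)--(K3), $|d_\pm|\le Ck^{1/2}$. All estimates below are uniform in $\varsigma$. Let $\vartheta$ be the angle from the positive $y$-axis to $X$, measured clockwise.

\begin{lemma}\label{lemWalls}
Both walls stay in $\{x>0\}$, and along them
\begin{equation}\label{radial}
\frac{d\eta}{d\log|s|}=1+m\cos2\vartheta+o(1)\ge\frac13 .
\end{equation}
On unit intervals of the variable $k\log|s|$, the $C^{1,1/2}$ norm of $X$ is at most $C|X|$. Outside any fixed neighborhood of $\{0,\eta_f\}$, we have $\vartheta=o(1)$ for $\eta<\eta_f$ and $\vartheta=\frac\pi2+o(1)$ for $\eta>\eta_f$. On bounded subsets of the plane, $sX'=(0,ky)+O(k^{1/2})$ and $x=x(\pm1)+o(1)$.
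\end{lemma}

\begin{proof}
Equation \eqref{wallODE} reads
\[
sX'=\tfrac k2\big(X+m(\eta)X^\dagger\big)+\big(\beta-\tfrac k2\big)X+O\big(k^{1/2}e^{-0.9\eta}|X|\big).
\]
This gives the equality in \eqref{radial}, the H\"older bound, the last assertion, and
\begin{equation}\label{angleODE}
\frac{d\vartheta}{d\log|s|}=-\frac k2\,m\sin2\vartheta+O\big(k^{1/2}e^{-0.9\eta}\big).
\end{equation}
The walls start in the cone $0<\vartheta<\pi/4$. By \eqref{angleODE}, they cannot reach $\vartheta=\pi/4$ while $m\ge1/2$.

In the cone, $\vartheta$ becomes exponentially small in $k$, and \eqref{angleODE} cannot follow it. We use incompressibility instead. The field $F=\beta P+\tilde u$ has divergence $2\beta$, and $F_1=0$ on the $y$-axis. So $B(x,y)=\int_0^xF_2(x',y)\,dx'$ satisfies $\nabla B=(F_2,\,2\beta x-F_1)$, whence
\[
F\cdot\nabla B=2\beta xF_2 .
\]
In the cone, both $F_2$ and $B/x$ equal $\frac k2(1+m)y+O(k^{1/2}y)$. Therefore, once $\chi$ vanishes,
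\[
\frac{d\log B}{d\log|s|}=k+o(k),\qquad\frac{d\log y}{d\log|s|}=\frac k2(1+m)+o(k).
\]
Thus $x$ stays positive, and
\[
\log\frac xy=-k\int_0^\eta\frac m{1+m}+o(k).
\]
The integral is positive on $(0,\eta_f)$ and changes sign transversally at $\eta_f$. So each wall has $\vartheta=o(1)$ on compact subsets of $(0,\eta_f)$, and leaves the cone at $\eta=\eta_f+o(1)$.

From then on $-\frac12\le m\le-ce^{-1.1\eta}$. By \eqref{angleODE}, $\vartheta$ comes within $O(k^{-0.3})$ of $\pi/2$ in an $\eta$-interval of length $o(1)$, and stays there for $\eta\le\log k$. For $\eta\ge\log k$ the total error in \eqref{angleODE} is $O(k^{-0.4})$. The inequality in \eqref{radial} follows in each regime.
\end{proof}

By symmetry, the part of $\kappa u_X$ produced in $\{|P|\ge r\}$ has linear part $MP^\dagger$ at the origin, for some number $M$. We regard $M$ as a function of $\eta=\eta(r)$.

\begin{lemma}\label{lemFar}
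We have $[\kappa u_X-M(\eta)P^\dagger]\le C$. Moreover $\frac2kM(\eta)=\int_\eta^\infty\mathcal Z_k$, where $|\mathcal Z_k|\le Ce^{-0.9\eta}$. Outside any fixed neighborhood of $\{0,\eta_f\}$,
\[
\mathcal Z_k=\mathcal Z[m,w]\,e^{o(1)(1+\eta)} .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemWalls}, each wall is a radial graph on which
\[
\log|s|=\ell(\eta)+o(1)(1+\eta)\ge0.9\eta-C,\qquad \kappa|X'|^2\,|ds|\approx|s|^{-1}|X|\,d|X| .
\]
The label changes by a factor $1+O(1/k)$ when $|X|$ doubles. For $r\le|P|\le2r$, split the curves smoothly into the parts where $|X|\ll r$, $|X|\approx r$ and $|X|\gg r$. The first part contributes $O(re^{-0.9\eta})$ by direct estimation, and the second by Miranda's theorem. The third contributes $MP^\dagger+O(re^{-0.9\eta})$ by Taylor's formula. The same bounds hold for the rescaled H\"older norms.

By \eqref{kernel}, an element of curve pointing radially contributes the amount $\frac\kappa{4\pi}|X'|^2|X|^{-2}\cos2\vartheta\,|ds|$ to $M$. Away from $\{0,\eta_f\}$ the four walls are asymptotically radial, with $\cos2\vartheta=\sigma+o(1)$. Now use \eqref{radial} and $\kappa k=2\pi w+o(1)$.
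\end{proof}

\subsection{A Priori Estimates on the Floor}
For real $s\in D$ put
\[
U(s)=\beta X+\kappa u_X(X)+\mu X^\dagger,
\]
where the auxiliary strain $\mu\in\R$ is defined by $U_1(0)=0$. Let $\delta=\kappa/4$. Let $D_0$ be the set of $s\in D$ with $\Im s\ge0$ and either $|s|\le1$ or $|\zeta(s)|\le h_0$. Here $h_0$ is a small fixed number.

\begin{lemma}\label{lemCore}
We have $M(0)+\mu=\beta+O(1)$. The function $U$ extends holomorphically to the interior of $D$, and
\begin{equation}\label{Uform}
U=(0,2\beta y)-i\delta X'+F,\qquad|F|\le C,\qquad\text{for }\Im s\ge0 .
\end{equation}
On $D_0$ we have $F=\mathcal J(X)$, where $\mathcal J$ is a holomorphic divergence free field with $|\nabla\mathcal J(X)|\le C\log k$. On the upper semicircle, with $d=\min|s\mp1|$,
\begin{equation}\label{Jbounds}
|\nabla\mathcal J(X)|\le C\log(3/d),\qquad|\nabla^2\mathcal J(X)|\le C/d .
\end{equation}
Finally, with $V=V_{x(-1),x(1),w}$,
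\begin{equation}\label{limits}
\|U_1-\mathcal V(x,w)\|_{H^\infty(\D)}=o(1),\qquad \|\p_2\mathcal J_2(X)+V'(x)\|_{L^2}=o(1),
\end{equation}
where the $L^2$ norm is taken on the upper semicircle.
\end{lemma}

\begin{proof}
\emph{Step 1: contours for $s\in D_0$.} In the integral over $X$ we replace $D\cap\R$ by the lower edges of the two flaps, joined by a horizontal segment at depth about $\varphi/k$. In the integral over $X^\dagger$ we follow, in each flap, the edge on which $\Im\zeta>0$. Thus the wall at $b$ is tilted to the right, and the other three walls to the left. Set $\zeta=0$ in $\D$. We claim that for $s'\in D$ on the first contour
\begin{equation}\label{chord}
|X^\pm(s')-X^\pm(s)|\ge c\,\big(|s-s'|+|\zeta(s)|+|\zeta(s')|\big),
\end{equation}
and that on the second contour the corresponding differences are at least $c$.

If $s$ and $s'$ lie in the disc, this holds because $x_*$ is bi-Lipschitz and $\eps$ is small. If $|\zeta(s')|\ge H/3$, it holds because $H$ is large. In the other cases we use the fact that vectors in a cone of opening less than $\pi$ cannot cancel: the length of their sum is comparable to the sum of their lengths.
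\begin{itemize}
\item Let $s\in D_1$ and $\Re s'\ge1/2$. On the segment from $\log s$ to $\log s'$, the derivative of $X^\pm$ equals a positive number plus $\pm i\p_s\zeta$, up to a small relative error. These values lie in one such cone, since $|\arg\zeta|\le\varphi$. Also the arguments of $\zeta(s)$ and $\zeta(s')$ differ by an angle in $[\varphi,2\varphi]$ when both points lie in the flap.
\item Let $s\in\overline\D$ and $s'\in D_1$. Up to a small relative error, the difference is
\[
[b_*-x_*(s)]+x_*'(1)(s'-1)\pm i\zeta(s').
\]
By \eqref{angles}, the first two terms have arguments in $[c_0-\pi,0]$. The last has argument $c_0/2$ or $c_0/2-\pi$.
\item The left flap is treated in the same way. In all remaining cases the difference is close to $x_j-x(s)\pm i\zeta(s')$, or $x(s')$ and $x(s)$ are far apart on the real axis, and \eqref{angles} applies again.
\end{itemize}
For real $s$, the same arguments show that the deformation from the real axis meets no singularity of the kernel except $s'=s$. This is a simple pole with residue $X'(s)/4\pi$. Hence \eqref{Uform} holds with $F=\mathcal J(X)$, where $\mathcal J(P)$ is $\kappa u_X(P)$ computed along the new contours, plus $(\mu-\beta)P^\dagger$. This formula continues $U$ to $D_0$.

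\emph{Step 2: estimates in $D_0$.} For fixed $R\ge2H$, the parts of the curves outside $\{|P|<R\}$ contribute $(M(0)+O(\log R))P^\dagger+O(1/R)$ to $\kappa u_X$. The error term obeys the same bound after differentiation. On the rest of the contours, \eqref{chord} bounds the derivatives of order $n-1$ by
\[
C+\frac Ck\int\frac{|ds'|}{|s-s'|^n}+C\int\frac{|\zeta|\,|d\zeta|}{(|s-s'|+|\zeta|)^n},\qquad n=1,2,3 .
\]
Here $|s-s'|\ge c/k$, and $|s-s'|\ge cd$ on the semicircle. The condition $U_1(0)=0$ now gives $M(0)+\mu=\beta+O(1)$. The stated bounds on $\mathcal J$ follow.

\emph{Step 3: the rest of the flaps.} Let $\Im s\ge0$ and $|\zeta(s)|\ge h_0$. On the three walls not containing $s$, we integrate along the broken line $0\to\zeta(s)\to H$ of the $\zeta$-plane. There the differences of $X^\pm$ are close to $\Delta x\pm i\Delta\zeta$, with $\Delta x$ real and $|\Delta x|\ge c$. They are bounded below, because the broken line is never vertical. On the wall containing $s$ we keep the contour of Step 1, which stays away from $s$ when $\Re\zeta(s)\le3H/4$.

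When $\Re\zeta(s)\ge3H/4$ we integrate over this wall along the real axis. For $d=X(s')-X(s)$ and real $s'$ we have $d^\pm=\overline{d^\mp}+X^\pm(\bar s)-X^\pm(s)$. By \eqref{kernel}, the singular part of $F^\pm$ is then a sum of three terms. Two are potentials covered by Miranda's theorem. The third is $X^\pm(\bar s)-X^\pm(s)$ times the derivative of a bounded Cauchy integral, at a point whose distance from the wall is comparable to this factor. So $F$ is bounded.

By Cauchy's theorem these formulas agree on their overlaps. Schwarz reflection extends $U$ to the lower half of $D$.

\emph{Step 4: the limit.} Let $s$ be in the upper half disc, and let $h>0$ be small. The parts of the contours where $|\zeta|\le h$ contribute $O(h)+o(1)$ to $\mathcal J_1$. Between heights $h$ and $R$, (K1) and Lemma \ref{lemWalls} give
\[
\kappa\,X'\otimes X'\,ds'=\big(2\pi w\,y\,e_2\otimes e_2+o(1)\big)\,dy .
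\]
So the wall at $x_j\in\{\pm x(1),\pm x(-1)\}$ contributes, up to $O(h)+o(1)$, the analytic continuation of
\[
\frac w2\int_0^R\frac{(y^2-(x-x_j)^2)(x_j-x)}{(y^2+(x-x_j)^2)^2}\,y\,dy
=\frac w2(x-x_j)\Big(\log\frac{|x-x_j|}R+1\Big)+O(R^{-2}).
\]
Since $h$ and $R$ are arbitrary, $\mathcal J_1(X)=V(x)+c'x+o(1)$ for some number $c'$. The condition $U_1(0)=0$ forces $c'=o(1)$. The same argument gives $\p_1\mathcal J_1(X)=V'(x)+o(1)$ on compact parts of the open semicircle. Together with \eqref{Jbounds} and $\p_2\mathcal J_2=-\p_1\mathcal J_1$, this proves \eqref{limits}.
\end{proof}

\section{Construction of the profile}\label{secProfile}

\subsection{The Fixed Point Map}
We define a map on $\mathcal K$, marking its output by a hat.

Let $\omega(\eta)$ be smooth and nonincreasing, equal to $1$ for $\eta\le\eta_1$ and to $0$ for $\eta\ge\eta_1+1$. Set
\[
\hat u=\kappa u_X+\mu\nabla^\perp\big(\omega(\eta)xy\big),\qquad\hat m=\frac{M+\mu\omega}{M(0)+\mu}.
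\]

Let $(x^\sharp,c_1,c_2)$ be given by Lemma \ref{lemLS} with $e=U_1-\mathcal V(x,w)$. Let $\mathcal F_N$ denote the $N$th Fej\'er mean of a power series. Define $\hat x$ on $D$ by $\hat x(0)=1$ and
\begin{equation}\label{xhat}
s\hat x'=U_1+\mathcal F_N\big[\mathcal V(x^\sharp,w)-\mathcal V(x,w)\big].
\end{equation}

On $\p\D$ let $\mathsf R=(sy'-U_2)'/(\eps s^k)$, which lies in $L^2$ by \eqref{Uform}, and put
\begin{equation}\label{ghat}
(\hat g,\hat\lambda)=(g,\lambda)-\mathcal L_N^{-1}\mathsf R .
\end{equation}
Both $g$ and $\mathsf R$ have frequencies $n\ge-k$, and $\mathcal L_N$ is diagonal on $|n|>N$. So $\hat g$ has frequencies $n\ge-k$ as well. With $k_*=k+1+\lambda_*$, define $\hat y$ in $\D$ by $\hat y'=\eps s^k\hat g$ and $\hat y(0)=y(0)-U_2(0)/k_*$. Integrating \eqref{ghat} gives
\begin{equation}\label{yhat}
s\hat y'-k_*\hat y=f:=U_2-k_*y+Q .
\end{equation}
Here $Q$ is a polynomial containing only the powers $s^j$ with $|j-k-1|\le N$, and its coefficients are $O(1/k)$. This equation extends $\hat y$ holomorphically to $D$.

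Finally, let $(\hat b,\hat\nu,\hat w)$ be the point of the box in (K4) nearest to
\[
(b-c_2,\ \nu+c_1,\ w-\mu).
\]

\begin{prop}\label{invariance}
The constants can be chosen so that, for all large $k$, this map sends $\mathcal K$ continuously into itself.
\end{prop}

\begin{proof}
The order of choice is $\eta_1,L,\eps_3,C_1$, then $C_2,\eps_1,\eps_2,N$, then $\eps_4,\eps_5$, and last $k$.

\emph{Conditions (K2) and (K3).} By Lemmas \ref{lemFar} and \ref{lemCore}, $\mu=O(k)$ and $M(0)+\mu=\frac k2+O(1)$. Hence $[\hat u-\frac k2\hat mP^\dagger]\le C$ and $|\hat m'|\le Ce^{-0.9\eta}$. This gives (K3) and fixes $C_1$.

On $[0,\eta_1]$ we have $\hat m=1-\int_0^\eta\mathcal Z[m,w]+o(1)$. By transversality, the values of $\eta_f$ for $m$ and $m_*$ differ by at most $C\int|m-m_*|$, the integral being taken from $0$ to the smaller of the two. Therefore
\[
|\hat m-m_*|(\eta)\le C\int_0^\eta|m-m_*|+C|w-w_*|+o(1),
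\]
with $C$ depending only on $\eta_1$. This is at most $\eps_3e^{L\eta}$ if $L=4C$ and $\eps_5\ll\eps_3$.

Let $m_1=|m_*(\eta_1)|$. Take $\eps_3$ so small that $|m-m_*|+|\ell-\ell_*|\le m_1^2$ on $[0,\eta_1]$. For $\eta\ge\eta_1$ we have $|m|\le2m_1$, and Lemma \ref{lemFar} gives
\[
\tfrac2kM(\eta)=-m_1(1+O(m_1))\,e^{-(1+O(m_1))(\eta-\eta_1)} .
\]
Evaluating $\hat m$ at $\eta_1$ shows that $\mu/k=O(m_1^2)$. So the last condition in (K2) holds if $\eta_1$ was chosen large.

\emph{The function $\hat g$ on the circle.} By \eqref{Uform}, on the upper semicircle
\[
\mathsf R=sg'-\lambda g+\Big(\frac{i\delta k}s-\p_2\mathcal J_2\Big)g+i\delta g'-\frac{\p_1\mathcal J_2\,x'}{\eps s^k}.
\]
Since $\delta k=\pi w/2+o(1)$, \eqref{limits} gives
\[
\mathsf R=\mathcal L(g-g_*,\lambda-\lambda_*)-(\lambda-\lambda_*)(g-g_*)+\mathsf R_1+\mathsf R_2 .
\]
Here $\|\mathsf R_1\|_{L^2}\le C(\eps_2+\eps_5)+o(1)$, and $\mathsf R_2$ is the symmetric function equal to $-\eps^{-1}s^{-k}x_*'\,\p_1\mathcal J_2(X)$ on the upper semicircle.

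By \eqref{Jbounds}, the functions $s^k\mathsf R_2$ lie in a fixed compact subset of $L^2$. Hence $\|\mathsf R_2\|_{L^2}\le C$, and $\mathsf R_2$ tends weakly to zero, uniformly on $\mathcal K$. As $H^1$ embeds compactly in $L^\infty$, we get $\mathcal L_N^{-1}\mathsf R_2=o(1)$ in $L^\infty\times\R$. Now
\begin{multline*}
(\hat g-g_*,\hat\lambda-\lambda_*)=\mathcal L_N^{-1}\big[(\mathcal L_N-\mathcal L)(g-g_*,\lambda-\lambda_*)\\
+(\lambda-\lambda_*)(g-g_*)-\mathsf R_1-\mathsf R_2\big].
\end{multline*}
Choose $C_2$ large, $\eps_1$ small, $\eps_2\ll\eps_1$ and $N$ large. Then $\|\hat g-g_*\|_{H^1}\le C_2$ and
\[
\|\hat g-g_*\|_{L^\infty(\p\D)}+|\hat\lambda-\lambda_*|\le\eps_1/2 .
\]

\emph{The function $\hat x$ in the disc.} By \eqref{xhat} and Lemma \ref{lemLS},
\begin{equation}\label{xdiff}
s(\hat x-x^\sharp)'=(1-\mathcal F_N)\big[\mathcal V(x,w)-\mathcal V(x^\sharp,w)\big]-(c_1s+c_2s^2)x_*' .
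\end{equation}
The map $\mathcal V$ is Lipschitz with values in $C^{1/2}$. So for large $N$ the first term is at most $\frac14\|(x-x^\sharp)'\|_\infty$. By \eqref{limits}, $e=o(1)$. Thus $x^\sharp-x_*$, $c_1$ and $c_2$ are as small as we wish when $\eps_4,\eps_5$ are small and $k$ is large. This gives $|\hat x'-x_*'|\le\frac34\eps_2$ in $\D$.

\emph{The flaps.} Constants may now depend on $N$. By Lemma \ref{lemCore}, $U_1$ and $f$ are bounded on $D$. In the flaps $|s\mp1|\le C|\zeta|$, so the gradient bound for $\mathcal J$ gives
\[
|F(s)-F(\pm1)|+|f(s)-f(\pm1)|\le C|\zeta(s)|\log k\qquad(\Im s\ge0).
\]
Since $|\zeta|\le C|\p_s\zeta|/k$, \eqref{xhat} yields
\[
|\hat x'-x_*'(\pm1)|\le\tfrac34\eps_2+o(1)(1+|\p_s\zeta|).
\]
Integrating \eqref{yhat} radially from the circle, for the function $\hat y+f(\pm1)/k_*$, yields
\[
\hat g(s)=\hat g(s/|s|)+O(k^{-1}\log^2k).
\]
So $|\hat g-g_*|\le\eps_1$ in the flaps. By \eqref{xhat} and \eqref{yhat}, $s\hat X'-(0,k\hat y)$ is bounded on $D$ independently of $k$. By Lemma \ref{lemFar}, the same is true of its H\"older norm near the tips. This completes (K1).

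\emph{Continuity.} Fix $k$ and $\varsigma$, and take a convergent sequence in $\mathcal K$. The extended curves converge in $C^1_{\rm loc}(\R)$, with uniform bounds at infinity. Hence $\hat u$, $\hat m$ and $\mu$ converge, and $U$ converges boundedly in the interior of $D$. The triple $(x^\sharp,c_1,c_2)$ converges by compactness and the uniqueness in Lemma \ref{lemLS}. Also $\mathsf R$ converges weakly in $L^2$. So all outputs converge.
\end{proof}

We can and do choose $\eps_4$ so that $\pm I>0$ at $b=b_*\pm\eps_4$, $\nu=1$, $w=w_*$. We then choose $\eps_5\ll\eps_4$ with $\pm\mathcal E(w_*\pm\eps_5)>0$.

\subsection{Proof of Theorem \ref{profile}}
The Schauder--Tychonoff theorem gives a fixed point for each $\varsigma$. Let $\varsigma\to0$ along a subsequence. By the uniform estimates, we obtain a tuple in $\mathcal K$ and an extension of $X$ solving \eqref{wallODE} with $\tilde u=u$, such that all outputs equal the inputs. We show that $c_1=c_2=\mu=0$ for large $k$.

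By Lemma \ref{lemLS} and $e=o(1)$, we have $\pm c_1<0$ on the faces $\nu=1\pm\eps_5$, and $\pm c_2>0$ on the faces $b=b_*\pm\eps_4$. A fixed point cannot lie on these faces. Hence $c_1=c_2=0$.

Suppose that $w=w_*+\eps_5$ for a sequence $k\to\infty$. Then $\mu\le0$. Along a subsequence $2\mu/k\to\mu_\infty\le0$, and $m$ converges to a solution of
\[
m'=-\mathcal Z[m,w]+\mu_\infty\omega',\qquad m(0)=1,\quad m(\infty)=0 .
\]
Up to $\eta_1$ this is the solution of Lemma \ref{lemWall}. Afterwards, the left side of \eqref{defE} has derivative $\mu_\infty\omega'/(1-m)^2$ and tends to $1$. Therefore
\[
\mathcal E(w)=\mu_\infty\int\frac{|\omega'|}{(1-m)^2}\le0,
\]
a contradiction. The face $w=w_*-\eps_5$ is excluded in the same way. Hence $\mu=0$ and $u=\kappa u_X$.

Now \eqref{xdiff} gives $x=x^\sharp$, so $sx'=U_1$ by \eqref{xhat}. Also $\mathsf R=0$ and $U_2(0)=0$, so $sy'=U_2$. In particular $d_\pm=0$, and $X$ solves \eqref{eqk} on all of $\R$.

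It remains to check the geometry. Fix $k$. By (K2) and (K3), $|u(P)|\le C|P|^{1-c}$ for large $|P|$, with some $c>0$. So $X/|s|^\beta$ and $sX'/(\beta|s|^\beta)$ have a common nonzero limit at each end. Lemma \ref{lemWalls} gives the H\"older bounds, and shows that these limits and the whole curve lie in $\{x>0\}$. By (K1) and Lemma \ref{lemWalls}, $X$ is an immersion, and it is injective where $|X|\le2H$.

For $r\ge2H$ the two walls are radial graphs $\vartheta_-(r)$ and $\vartheta_+(r)$, with $\vartheta_-(2H)<\vartheta_+(2H)$. Let $\Phi(r)$ be the outward flux of $\beta P+u$ through the circular arc between them. It is positive at $r=2H$. The walls are integral curves of this field, whose divergence is $2\beta$. So
\[
\Phi'=2\beta r(\vartheta_+-\vartheta_-)
\]
as long as they are ordered. Thus $\Phi$ stays positive, and the walls never meet. For large $r$ we have $\Phi=(\beta+O(r^{-c}))r^2(\vartheta_+-\vartheta_-)$, hence $r\Phi'/\Phi=2+O(r^{-c})$. It follows that $\vartheta_+-\vartheta_-$ has a positive limit. Taking $Y(s)=X(\kappa s)$ finishes the proof. \qed

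\section{Proof of main theorem}\label{secMain}

Fix a profile with $\beta>2$. Let $\tau=T-t$ and $Y_\tau(\theta)=\tau^\beta Y(\theta/\tau)$. By \eqref{profeq}, $\p_tY_\tau=u_{Y_\tau}(Y_\tau)$. As $\tau\to0$, $Y_\tau$ tends in $C^1_{\rm loc}$ to $Y_0=A_\pm|\theta|^\beta$.

We work with functions on $\Sb$ satisfying $X(\pi-\theta)=X(\theta)^\dagger$. For such a closed curve, $u_X$ denotes the velocity minus its value at the origin. In the weight $\varrho$ we replace $|\theta|$ by a function with the same reflection symmetry, which equals $|\theta|$ on $[-1,1]$ and is smooth and positive away from $\{0,\pi\}$.

\subsection{Perturbation of the Profile}
Complete $Y_0|_{[-1,1]}$ and its mirror image to a closed curve $\bar X_0$, by joining the two upper ends with an arc above the origin and the two lower ends with an arc below it. We take $\bar X_0$ smooth, immersed and injective away from $\{0,\pi\}$. Define $\bar X_\tau=\bar X_0+\chi(Y_\tau-Y_0)$ near $\theta=0$, and by symmetry near $\pi$. Here $\chi$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$.

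Theorem \ref{profile} and compactness give, uniformly for small $\tau$,
\begin{equation}\label{chord2}
|X(\theta)|\approx\varrho^\beta,\qquad|X(\theta)-X(\theta')|\ge c\,\bar\varrho^{\,\beta-1}\min(|\theta-\theta'|,\bar\varrho)
\end{equation}
for $X=\bar X_\tau$, where $\bar\varrho=\max(\varrho(\theta),\varrho(\theta'))$. These bounds persist for $X=\bar X_\tau+\varrho^\beta W$ when $\|W\|_{5/4,0}$ is small. Write the equation $\p_tX=u_X(X)$ for this $X$ as
\begin{equation}\label{Weq}
\p_tW+\tfrac14\Lambda W=\mathcal N_\tau(W),\qquad\Lambda=|\p_\theta| .
\end{equation}
Define $\mathcal N^\R_\tau$ in the same way on the line, with $Y_\tau$ in place of $\bar X_\tau$. Then $\mathcal N_\tau^\R(0)=0$.

\begin{lemma}\label{lemF}
Let $0\le p<1$. For $W,\tilde W$ in a small ball of $\|\cdot\|_{5/4,0}$, and uniformly for small $\tau$,
\begin{gather*}
\|\mathcal N_\tau(0)\|_{1/2,0}\le C,\qquad\|D\mathcal N_\tau(W)h\|_{1/2,p-1}\le C\|h\|_{5/4,p},\\
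\|(D\mathcal N_\tau(W)-D\mathcal N_\tau(\tilde W))h\|_{1/2,p-1}\le C\|W-\tilde W\|_{5/4,0}\|h\|_{5/4,p}.
\end{gather*}
The same bounds hold for $\mathcal N^\R_\tau$, for all $\tau>0$.
\end{lemma}

\begin{proof}
We prove the second bound for complex $W$. The third then follows from Cauchy's estimates. Fix a point, and rescale labels by $\varrho$ and lengths by $\varrho^\beta$.

The nearby part of the integral is $-\int\chi\,\p_{\theta'}[G(X(\theta)-X(\theta'))]\,X'(\theta')\,d\theta'$, where $G$ is the Stokeslet and $\chi$ is a cutoff. Write
\[
G=-\tfrac1{4\pi}\log|\theta-\theta'|\,\mathrm{Id}+G(\Delta),\qquad\Delta=\frac{X(\theta)-X(\theta')}{\theta-\theta'}.
\]
The logarithm produces $-\frac14\Lambda(\chi X)$, up to a smooth term. For $X\in C^{5/4}$, the kernel $\mathsf k=\p_{\theta'}G(\Delta)$ satisfies
\[
|\mathsf k|\le C|\theta-\theta'|^{-3/4},\qquad|\p_\theta\mathsf k|\le C|\theta-\theta'|^{-7/4},
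\]
and $\int\chi\mathsf k\,d\theta'=-\int\chi'G(\Delta)\,d\theta'$ is $C^1$. To compare the values at two points a distance $l$ apart, subtract from $X'(\theta')$ its value at one of them. The regions $|\theta-\theta'|\le2l$ and $|\theta-\theta'|\ge2l$ then contribute $O(l^{1/2})$ each. So the remainder is a bounded analytic map from $C^{5/4}$ to $C^{1/2}$. The commutator of $\Lambda$ with the smooth factor $\chi\varrho^\beta$ has order zero, and $|\p_t\log\varrho|\le1/\varrho$.

In the rest of the integral the kernel is smooth in $X(\theta)$, by \eqref{chord2}. With $\varrho'=\varrho(\theta')$, its contribution to $D\mathcal N_\tau h$ is at most $C\|h\|_{5/4,p}$ times
\[
\varrho^{p-\beta}\int_{\varrho'\le\varrho}(\varrho')^{\beta-2}d\theta'+\int_{\varrho'\ge\varrho}(\varrho')^{p-2}d\theta'\le C\varrho^{p-1}.
\]
The second term uses the subtraction of the velocity at the origin. The distant part of $\Lambda h$ obeys the same bound.

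For $|\theta|\le1/4$, the function $\varrho^\beta\mathcal N_\tau(0)$ is the value at $Y_\tau(\theta)$ of a smooth field, produced by distant parts of the curves and vanishing at the origin. This gives the first bound there. Where $\varrho\approx1$ it follows from the $C^{3/2}$ bounds on $\bar X_\tau$ and $Y_\tau$.
\end{proof}

\subsection{The Linear Problem}

\begin{lemma}\label{lemLin}
There is $\gamma\in(0,1/16)$ with the following property. Let $T>0$, and let $G(t)$ be defined on $\R$ for $0\le t<T$, with $\|G\|_{1/2,\gamma-1}\le1$. Then
\[
\p_tW+\tfrac14\Lambda W=D\mathcal N^\R_\tau(0)W+G
\]
has a solution on $[0,T)$, depending linearly on $G$, with $\|W\|_{5/4,\gamma}\le C$ and $\|W\|_{5/4,0}\le CT^\gamma$. The constant does not depend on $T$.
\end{lemma}

\begin{proof}
By scaling we may take $T=1$. We use the following bound for the Poisson semigroup, obtained by splitting $f$ into a part near $\theta$ and a distant part. Let $\varrho=\varrho_\tau(\theta)$, $0<h\le\varrho$, $|p|<1$ and $r\in\{\frac12,\frac54\}$. The rescaled $C^{5/4}$ norm of $e^{-h\Lambda/4}f$ near $\theta$ is at most
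\begin{equation}\label{poisson}
C(\varrho/h)^{5/4-r}\varrho^{\,p}\,\|f\|_{r,p},
\end{equation}
where the norm of $f$ may be taken at any $\tau'\in[\tau,\varrho]$. The analogous bound holds with $11/8$ in place of $5/4$.

Let $p=1/8$, and let $\mathcal B$ be the closure of $C_c^\infty$ in the norm $\|\cdot\|_{5/4,p}$ at $\tau=1$. Fix $q\in(0,\frac12)$. By \eqref{poisson} and Lemma \ref{lemF}, Duhamel's formula solves the homogeneous equation in $\mathcal B$ from $\tau=1$ to $\tau=q$. The Duhamel term is bounded in $\|\cdot\|_{11/8,0}$, so it is a compact operator on $\mathcal B$.

Let $\mathcal M$ be this solution operator followed by the dilation $W\mapsto W(q\,\cdot)$. Modulo compact operators, $\mathcal MW$ equals $(e^{-(1-q)\Lambda/4}W)(q\theta)$ cut off to $|\theta|\ge1/q$. By \eqref{poisson}, this operator has norm at most $Cq^p$, with $C$ independent of $q$. Fix $q$ with $Cq^p<q^{p/2}$. Then the spectrum of $\mathcal M$ in $\{|z|\ge q^{p/2}\}$ consists of finitely many eigenvalues of finite multiplicity \cite{Nu}. Choose $\gamma\in(0,p/2)$ with no spectrum on $|z|=q^\gamma$. Let $P_s$ and $P_u$ be the spectral projections inside and outside this circle. The range of $P_s$ has finite codimension, so it has a complement $E\subset C_c^\infty$.

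By self-similarity, the functions $W_n=W(q^n\,\cdot)|_{\tau=q^n}$ must satisfy $W_{n+1}=\mathcal MW_n+G_n$, where $\|G_n\|_{\mathcal B}\le Cq^{n\gamma}$. Take
\[
W_n=\mathcal M^nW^s+\sum_{j<n}\mathcal M^{n-1-j}P_sG_j-\sum_{j\ge n}\mathcal M^{n-1-j}P_uG_j,
\]
with $W^s$ in the range of $P_s$ chosen so that $W_0\in E$. Then $\|W_n\|_{\mathcal B}\le Cq^{n\gamma}$, that is, $\|W\|_{5/4,p}\le C\tau^{\gamma-p}$. This is the required bound for $|\theta|\le\tau$.

For $|\theta|\ge\tau$, apply Duhamel's formula starting from $\tau'=\min(|\theta|,1)$. By \eqref{poisson} the free term is $O((\tau')^\gamma)$; when $\tau'=1$ we use $W_0\in E$. The integral is at most
\[
C\int_\tau^{\tau'}\Big(\frac\varrho{\tau''-\tau}\Big)^{3/4}\varrho^{\,p-1}(\tau'')^{\gamma-p}\,d\tau''\le C\varrho^{\,p-1/4}(\tau')^{1/4+\gamma-p}\le C(\tau')^\gamma .
\]
So the rescaled local norm of $W$ is at most $C\min(\varrho,1)^\gamma$ everywhere.
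\end{proof}

\subsection{Existence}
Let $G$ be defined on $\Sb\times[0,T)$, and write $|\!|\!|G|\!|\!|=\sup_t\|G\|_{1/2,\gamma-1}$. Choose cutoffs with the reflection symmetry such that $\chi_1\tilde\chi_1+\chi_2\tilde\chi_2=1$. We take $\chi_1,\tilde\chi_1$ supported within distance $1/4$ of $\{0,\pi\}$ and equal to $1$ near these points, and $\chi_2,\tilde\chi_2$ vanishing near them.

Let $W_1$ be given by Lemma \ref{lemLin} for the part of $\tilde\chi_1G$ near $\theta=0$. Let $W_2$ solve $\p_tW_2+\frac14\Lambda W_2=\tilde\chi_2G$ on $\Sb$ with zero data, so that $\|W_2\|_{C^{5/4}}\le CT^{1/4}|\!|\!|G|\!|\!|$. Put $\mathcal PG=\chi_1W_1+\chi_2W_2$, with the first term defined near $\pi$ by symmetry. Then
\begin{equation}\label{Pbounds}
\|\mathcal PG\|_{5/4,\gamma}\le C|\!|\!|G|\!|\!|,\qquad\|\mathcal PG\|_{5/4,0}\le CT^\gamma|\!|\!|G|\!|\!| .
\end{equation}
Define $\mathcal R$ by
\[
\big(\p_t+\tfrac14\Lambda-D\mathcal N_\tau(0)\big)\mathcal PG=G+\mathcal RG .
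\]
Near $\theta=0$, the operators on the circle and on the line differ only by integrals over distant points. Where $\varrho\approx1$, the term $\mathcal RG$ consists of commutators of $\Lambda$ with cutoffs and of terms covered by Lemma \ref{lemF}. So it is bounded by the norms $\|W_j\|_{5/4,0}$, and $|\!|\!|\mathcal RG|\!|\!|\le CT^\gamma|\!|\!|G|\!|\!|$.

The function $W=\mathcal PG$ solves \eqref{Weq} provided that
\[
G=\mathcal N_\tau(0)+\big[\mathcal N_\tau(W)-\mathcal N_\tau(0)-D\mathcal N_\tau(0)W\big]-\mathcal RG .
\]
By Lemma \ref{lemF} and \eqref{Pbounds}, the right side is a contraction on a fixed ball of $|\!|\!|\cdot|\!|\!|$ when $T$ is small. We obtain a solution $X=\bar X_\tau+\varrho^\beta W$ of $\p_tX=u_X(X)$, with $\|W\|_{5/4,\gamma}\le C$ and $\|W\|_{5/4,0}$ small.

The velocity at the origin is vertical, and it is bounded by $C\int\varrho^{\beta-2}d\theta\le C$. Let $c(t)$ be its time integral. Then $X+c(t)$ solves \eqref{peskin}. It is bounded in $C^{1,1/4}$, its time derivative is uniformly bounded, and it is embedded for $t<T$ by \eqref{chord2}. By interpolation and the equation, it belongs to $C([0,T);C^{1,1/8})\cap C^1([0,T);C^{1/8})$. By \cite{MRS} it is therefore smooth for $t>0$. We take its value at $t=T/2$ as the initial datum and shift time.

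Assertions (1) and (3) follow from these bounds. By \eqref{chord2}, $|X(0,t)-X(\pi,t)|\approx\tau^\beta$. Letting $\tau\to0$ in \eqref{chord2} shows that $X_T$ has no other self-intersection. By (3), it leaves the contact point in the four distinct directions $A_\pm$ and $A_\pm^\dagger$. Like $\bar X_0$, it therefore bounds an upper and a lower drop, each with a corner at that point. This proves (2), and with it Theorem \ref{main}. \qed

\end{document}
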